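\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wH}{\widetilde{H}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\InjRad}{InjRad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Quantum mixing for forms and vector bundles]{Quantum mixing for differential forms and vector bundles in the Benjamini--Schramm limit}
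\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\{Y_n\}$ be a uniformly discrete sequence of compact locally symmetric spaces of non-compact type and any rank. Suppose that it Benjamini--Schramm converges to the universal cover $X$ and has a uniform spectral gap in each simple factor. We determine when the eigensections of a Laplacian on a homogeneous vector bundle over $Y_n$ are quantum ergodic and quantum mixing in a fixed spectral window. They are if the window avoids the eigenvalues of the discrete series, and they are not if it has such an eigenvalue in its interior. For the Hodge Laplacian the only exception is the eigenvalue zero in the middle degree. The result persists under perturbations of the metric, the connection and the potential that are small in $L^2$ relative to the volume. The proof combines the Kunze--Stein inequality with decay of correlations and the Duhamel formula, and gives a bound of optimal order for the mean square of the matrix elements.
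\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

On a closed manifold with ergodic geodesic flow, almost all Laplace eigenfunctions equidistribute as the eigenvalue grows \cite{Shn,Zel87,CdV}. Zelditch \cite{Zel96} related weak mixing of the flow to the decay of off-diagonal matrix elements, a property called quantum mixing. High-energy quantum ergodicity has also been studied for sections of vector bundles, by Bunke and Olbrich \cite{BO} and by Jakobson and Strohmaier \cite{JS}.

One can instead keep the energy in a fixed window and let the space grow. Quantum ergodicity in this limit was proved for regular graphs by Anantharaman and Le Masson \cite{ALM}, for hyperbolic surfaces by Le Masson and Sahlsten \cite{LMS}, and in rank one by Ab\'ert, Bergeron and Le Masson \cite{ABLM}. Brumley, Marshall, Matz and Peterson \cite{BMMP} treat joint eigenfunctions on most higher rank spaces. On surfaces, Anantharaman and Saha \cite{AS} allow more general observables, Hippi \cite{Hip} proves quantum mixing, and Hippi, Lequen, Mikkelsen, Sahlsten and Uebersch\"ar \cite{HLMSU} add potentials of small mean square. Quantum mixing on Schreier graphs is studied by Bordenave, Letrouit and Sabri \cite{BLS}.

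These large-volume theorems concern functions. They leave open what happens for differential forms, spinors and automorphic forms of non-zero weight, that is, for non-spherical representations. Two things change in that case. First, the spectrum is no longer described by spherical functions: it contains series induced from all cuspidal parabolic subgroups. Second, the statement can be false. Qiu \cite{Qiu} recently constructed a tower of hyperbolic surfaces with a uniform spectral gap, and bases of holomorphic forms of fixed weight, for which quantum ergodicity fails.

This raises the question of which bundles and which windows are quantum ergodic. We answer it for all symmetric spaces of non-compact type and all homogeneous bundles: the discrete series is the only obstruction. To our knowledge, no large-volume quantum ergodicity theorem was previously available for the full spectrum of $p$-forms or for spinors, even on hyperbolic $3$-manifolds.

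\subsection{The main result}

Let $G$ be a connected semisimple Lie group with finite centre and no compact factors. Let $K$ be a maximal compact subgroup, and give $X=G/K$ an invariant metric. Let $\Gamma_n<G$ be torsion-free cocompact lattices, and put
\[
Y_n=\Gamma_n\backslash X,\qquad Z_n=\Gamma_n\backslash G,\qquad v_n=\Vol(Y_n).
\]
We write $L^2_0(Z_n)$ for the functions of mean zero, and make three assumptions.
\begin{enumerate}
\item[\textbf{(BSC)}] For every $R>0$ we have $\Vol\{x\in Y_n:\InjRad_{Y_n}(x)\le R\}=o(v_n)$.
\item[\textbf{(UND)}] There is $r_0>0$ with $\InjRad_{Y_n}\ge r_0$ for all $n$.
\item[\textbf{(GAP)}] No simple factor of $G$ has almost invariant vectors in $\bigoplus_n L^2_0(Z_n)$.
\end{enumerate}

A unitary representation $(\sigma,V)$ of $K$ of finite dimension defines bundles $E=G\times_KV$ over $X$ and $E_n=\Gamma_n\backslash E$ over $Y_n$. Sections of $E_n$ are functions $\psi\colon Z_n\to V$ with $\psi(zk)=\sigma(k)^{-1}\psi(z)$. Let $\nabla$ be the canonical connection and let $B\in\End_K(V)$ be self-adjoint. We consider
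\[
H=\nabla^*\nabla+B
\]
on $L^2(E)$, and the corresponding operators $H_n$ on $L^2(E_n)$. The \emph{density of states} of $H$ is the measure $\mu$ on $\R$ given by $\mu(f)=\tr f(H)(x,x)$, which does not depend on $x\in X$. Its support is the spectrum of $H$. Its atoms are the $L^2$-eigenvalues of $H$. These form a finite set $\Lambda$ and come from the discrete series of $G$; see Section~\ref{sec:plancherel}.

We allow perturbations of $H_n$ of the same order as $H_n$. Let $\wH_n=H_n+W_n$ be a self-adjoint elliptic operator, where
\[
W_n=b_{n,0}+b_{n,1}\nabla+b_{n,2}\nabla^2,
\]
the coefficient $b_{n,0}$ is bounded, and $b_{n,1},b_{n,2}$ are smooth. The case $W_n=0$ is included.
\begin{enumerate}
\item[\textbf{(PER)}] We have $\sum_{i=0}^2\norm{b_{n,i}}_{L^2(Y_n)}^2=o(v_n)$. Moreover, there are $\kappa\ge1+\norm B$ and $C_0\ge1$ such that, as quadratic forms,
\[
C_0^{-1}(H_n+\kappa)\le \wH_n+\kappa\le C_0(H_n+\kappa)\qquad\text{for all }n.
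\]
\end{enumerate}

It remains to describe the observables. Fix a compactly supported probability measure $m$ on $G$. An \emph{observable} is an operator $A_n$ on $L^2(E_n)$ of the form
\begin{equation}\label{eq:obs}
\langle A_n\psi,\psi'\rangle=\int_G\int_{Z_n}\langle a_n(z,u)\psi(zu),\psi'(z)\rangle\,dz\,dm(u),
\end{equation}
where $a_n\colon Z_n\times G\to\End(V)$ is measurable and $\norm{a_n(z,u)}\le1$. Its \emph{average} $\langle A_n\rangle$ is obtained by replacing $a_n(z,u)$ by its mean over $z\in Z_n$. We put $A_n^0=A_n-\langle A_n\rangle$, so that $\norm{A_n^0}\le2$.

The basic example is multiplication by a function $a_n$ on $Y_n$. Here $m=\delta_e$, and $\langle A_n\rangle$ is the mean $\langle a_n\rangle$ of $a_n$. The class also contains sections of $\End(E_n)$ and, up to normalisation, integral operators with bounded kernels of bounded range.

Let $\{\psi_j\}$ be any orthonormal eigenbasis of $\wH_n$, with eigenvalues $\lambda_j$; we suppress the index $n$. Write $\cN_n(I)$ for the number of $\lambda_j$ in $I$, and set
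\[
M_{jk}=\langle A_n^0\psi_j,\psi_k\rangle .
\]
For multiplication by a function, $M_{jk}=\langle a_n\psi_j,\psi_k\rangle-\langle a_n\rangle\delta_{jk}$.

\begin{theorem}\label{thm:main}
Assume {\normalfont\textbf{(BSC)}, \textbf{(UND)}, \textbf{(GAP)}} and {\normalfont\textbf{(PER)}}. Let $I$ be a compact interval whose interior meets the spectrum of $H$. If $I\cap\Lambda=\varnothing$, then for all eigenbases and all sequences of observables we have
\begin{align}
&\lim_{n\to\infty}\frac1{\cN_n(I)}\sum_{\lambda_j\in I}|M_{jj}|^2=0,\tag{1}\\
&\lim_{\delta\to0}\limsup_{n\to\infty}\frac1{\cN_n(I)}\sum_{\substack{j\ne k:\ \lambda_j,\lambda_k\in I\\|\lambda_j-\lambda_k|\le\delta}}|M_{jk}|^2=0,\tag{2}\\
&\lim_{\delta\to0}\sup_{\tau\in\R}\limsup_{n\to\infty}\frac1{\cN_n(I)}\sum_{\substack{j\ne k:\ \lambda_j,\lambda_k\in I\\|\lambda_j-\lambda_k-\tau|\le\delta}}|M_{jk}|^2=0.\tag{3}
\end{align}
Conversely:
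\begin{enumerate}
\item[\emph{(a)}] If the interior of $I$ meets $\Lambda$, there are functions $a_n\colon Y_n\to\{\pm1\}$ for which {\normalfont(1)} and {\normalfont(2)} do not both hold, whatever the eigenbases.
\item[\emph{(b)}] If $I$ meets $\Lambda$, $W_n=0$ and $G$ has trivial centre, there are functions $a_n\colon Y_n\to\{\pm1\}$ and eigenbases for which {\normalfont(1)} fails.
\end{enumerate}
\end{theorem}

Property (1) is quantum ergodicity, and (1)--(3) together are quantum mixing. We deduce them from an estimate that is valid in every part of the spectrum. Define the measure
\[
\nu_n=\frac1{v_n}\sum_{j,k}|M_{jk}|^2\,\delta_{(\lambda_j,\lambda_k)}
\]
on $\R^2$. It does not depend on the choice of eigenbasis.

\begin{theorem}\label{thm:pair}
Assume {\normalfont\textbf{(BSC)}, \textbf{(UND)}, \textbf{(GAP)}} and {\normalfont\textbf{(PER)}}. There is a constant $C_1$, depending only on $X$, $G$, $\dim V$ and the representation in {\normalfont\textbf{(GAP)}}, such that for every sequence of observables and every compact $S\subset\R^2$,
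\begin{equation}\label{eq:upper}
\limsup_{n\to\infty}\nu_n(S)\le C_1\,(\mu\otimes\mu)(S).
\end{equation}
In the other direction, for each $L\in\R$ there is $c>0$ with the following property. For every bounded open interval $J\subset(-\infty,L]$ there are functions $a_n\colon Y_n\to\{\pm1\}$ with
\begin{equation}\label{eq:lower}
\liminf_{n\to\infty}\nu_n(J\times J)\ge c\,\mu(J)^2.
\end{equation}
\end{theorem}

\begin{remark}
A rectangle $J\times J'$ contains about $v_n^2\mu(J)\mu(J')$ pairs of eigenvalues. So \eqref{eq:upper} says that the mean square of $M_{jk}$ over such a rectangle is $O(1/v_n)$, with a constant that stays bounded as the rectangle shrinks to the diagonal. This is the size expected for random waves. The dichotomy in Theorem~\ref{thm:main} arises because $\mu\otimes\mu$ charges the diagonal exactly when $\mu$ has atoms.
\end{remark}

\subsection{Examples of manifolds and an effective version}

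If $G$ is simple, \textbf{(GAP)} means that the first non-zero eigenvalue of the scalar Laplacian of $Y_n$ is bounded away from zero. No spectral gap is assumed for the bundle. If $G$ is simple, centreless and of real rank at least two, then \textbf{(BSC)} and \textbf{(GAP)} hold for every uniformly discrete sequence with $v_n\to\infty$, by \cite[Theorem 1.5]{ABB} and property (T). All three conditions hold for principal congruence covers, of growing level, of a compact irreducible arithmetic quotient; here \textbf{(GAP)} is Clozel's theorem \cite{Clo}.

When the injectivity radius is large everywhere, the windows can shrink and we obtain a rate. The statement involves a finite set $\mathcal T\supset\Lambda$ of \emph{thresholds} of $H$, defined in Section~\ref{sec:plancherel}.

\begin{theorem}\label{thm:eff}
Assume {\normalfont\textbf{(GAP)}} and $W_n=0$, and put $R_n=\InjRad_{Y_n}$. Let $I$ be a compact interval disjoint from $\mathcal T$. There are constants $C$ and $R_*$ such that, whenever $R_n\ge R_*$, for all observables and all $\tau\in\R$,
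\[
\frac1{v_n}\sum_{\substack{\lambda_j,\lambda_k\in I\\|\lambda_j-\lambda_k-\tau|\le1/R_n}}|M_{jk}|^2\le\frac C{R_n}.
\]
\end{theorem}

In particular, if $R_n\ge c\log v_n$ and the interior of $I$ meets the spectrum of $H$, then the quantum variance in (1) is $O(1/\log v_n)$.

\subsection{Comparison with propagator methods}

The proofs in \cite{LMS,ABLM,BMMP} conjugate the observable by averaging operators over balls or shells. They need lower bounds for the spherical transforms of these operators and sharp upper bounds for the volumes of intersections of shells. The second step is delicate in higher rank, and it leads to the exclusion of the types $E_6,E_8,F_4,G_2$ in \cite{BMMP}.

We use no explicit propagator. As in the trace method of \cite{BLS}, we place the observable between two spectral cut-offs. As in \cite{Hip}, the resulting Hilbert--Schmidt norm is expressed through classical correlations of the observable. The kernel of a non-negative cut-off $f(H)$ is a positive definite function on $G$. By the Kunze--Stein inequality, its $L^q$-norm is at most a constant times $\mu(f)$ for every $q>2$, however narrow the cut-off is. H\"older's inequality then closes the estimate. The convergence of such an integral of three matrix coefficients is familiar from the theory of triple product periods \cite{Ich}. The argument sees neither the bundle nor the root system. On the other hand, it uses a spectral gap in every simple factor, while \cite{BMMP} needs a gap in one factor only.

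The treatment of $W_n$ uses the idea of \cite{HLMSU} that, by the Duhamel formula, a potential of small mean square is negligible in Hilbert--Schmidt norm. We extend it to perturbations of second order.

\subsection{Further questions}

Our theorems concern almost all eigensections and say nothing about an individual one. We do not treat non-uniform lattices, or metrics that differ from the locally symmetric one by a fixed amount on a positive proportion of the volume. It would also be interesting to know whether, for a product group, a gap in one factor is enough for those series which are not discrete in that factor.

\subsection{Outline of the paper}

Section~\ref{sec:ex} applies the results to forms, spinors and Maass forms, and gives examples of \textbf{(PER)}. Sections~\ref{sec:pre} and~\ref{sec:spec} contain the geometric and spectral preliminaries. The Hilbert--Schmidt estimates are proved in Section~\ref{sec:HS}. Theorems~\ref{thm:main} and~\ref{thm:pair} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:eff} in Section~\ref{sec:eff}.

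\section{Examples of operators}\label{sec:ex}

Throughout this section we assume \textbf{(BSC)}, \textbf{(UND)} and \textbf{(GAP)}. A \emph{window} is a compact interval whose interior meets the spectrum of $H$.

\subsection{Differential forms}

By the Weitzenb\"ock formula, the Hodge Laplacian $\Delta_p$ on $p$-forms is an operator of the form $H$. It has no $L^2$-eigenvalue on $X$ unless $\rk_\C G=\rk_\C K$ and $p=\frac12\dim X$. In that case its only $L^2$-eigenvalue is $0$; see \cite[Proposition 1.2]{Olb}. Since $\Delta_p$ depends only on the adjoint group of $G$, Theorem~\ref{thm:main} gives the following.

\begin{corollary}
Properties {\normalfont(1)--(3)} hold for $\Delta_p$ on $Y_n$ in a window $I$, for all eigenbases and observables, unless $\rk_\C G=\rk_\C K$, $p=\frac12\dim X$ and $0\in I$. In that case {\normalfont(1)} fails for a suitable basis of harmonic forms.
\end{corollary}

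For hyperbolic manifolds of odd dimension there is no exception. For instance, the spectrum of $\Delta_1$ on hyperbolic $3$-space is $[0,\infty)$, and the corollary applies to the eigenforms with eigenvalue in $[0,\eps]$.

Matrix-valued observables give more information. If $\sigma$ is irreducible and $a_n$ is a section of $\End(E_n)$, then by Schur's lemma $\langle A_n\rangle$ is the mean of $\tr a_n/\dim V$. Thus most eigensections equidistribute in polarisation as well as in position.

\subsection{Spinors}

Replace $G$ by a double cover, if necessary, so that $K$ acts on spinors. The lattices $\Gamma_n$ then determine spin structures on $Y_n$. By the Lichnerowicz formula, the square of the Dirac operator $D$ has the form $H$.

Let $X$ be irreducible. Goette and Semmelmann \cite{GS} show that $D$ has no $L^2$-eigenvalue unless $X=\mathrm U(p,q)/(\mathrm U(p)\times\mathrm U(q))$ with $p+q$ odd, and that then the only one is $0$. Hence eigenspinors satisfy (1)--(3) in every window for $D^2$, except for windows containing $0$ on these spaces.

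\subsection{Maass forms of non-zero weight}

Let $X$ be the hyperbolic plane and let $k>0$ be even. The Laplacian of weight $k$ is $H=\nabla^*\nabla-k^2/4$. Its continuous spectrum is $[\frac14,\infty)$, and
\[
\Lambda=\big\{\tfrac l2\big(1-\tfrac l2\big):l=2,4,\dots,k\big\}.
\]
So Maass forms of weight $k$ satisfy (1)--(3) in all windows in $[\frac14,\infty)$. The eigenvalue with $l=k$ belongs to holomorphic forms. There Theorem~\ref{thm:main}(b) shows that the failure found in \cite{Qiu} occurs along every sequence satisfying our assumptions.

\subsection{Potentials, connections and metrics}

Condition \textbf{(PER)} holds for uniformly bounded self-adjoint matrix potentials with $\norm{b_{n,0}}_{L^2}^2=o(v_n)$. For the trivial bundle over surfaces, this is the class considered in \cite{HLMSU}. It also holds if $\nabla$ is replaced by a unitary connection $\nabla+\alpha_n$, where $\alpha_n$ is smooth and uniformly bounded in $C^1$, and $\norm{\alpha_n}_{L^2}^2+\norm{\nabla\alpha_n}_{L^2}^2=o(v_n)$.

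Finally, let $g_n$ be smooth metrics on $Y_n$ that are uniformly bi-Lipschitz to the locally symmetric metric and uniformly bounded in $C^2$. Suppose that they agree with it outside a closed set of volume $o(v_n)$. The square root of $g_n$ and the volume density give a pointwise unitary identification of the two spaces of $L^2$-forms. It turns the Hodge Laplacian of $g_n$ into an operator $\wH_n$ whose coefficients $b_{n,i}$ are uniformly bounded and supported in that set. The form inequality in \textbf{(PER)} follows for large $\kappa$ from the Weitzenb\"ock formula. Theorem~\ref{thm:main} therefore applies to these manifolds of variable curvature.

\section{Geometric preliminaries}\label{sec:pre}

\subsection{Notation}

Put $o=eK\in X$ and $|g|=d(o,go)$. Then $|g^{-1}|=|g|$ and $|gg'|\le|g|+|g'|$. Let $r_m$ be the maximum of $|u|$ on $\supp m$. We normalise Haar measure so that $K$ has mass one and the quotient measure on $X$ is the Riemannian volume. Then $Z_n$ has volume $v_n$, and $v_n\to\infty$ by \textbf{(BSC)}.

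Let $\varrho$ be the action of $G$ by right translations on $L^2(Z_n)$ and on $L^2(Z_n;V)$. The space $L^2(E_n)$ is the range of the orthogonal projection $\Pi=\int_K\sigma(k)\varrho(k)\,dk$ on $L^2(Z_n;V)$. For matrices, $|\cdot|$ denotes the Hilbert--Schmidt norm, and $L^q$-norms of matrix-valued functions on $G$ refer to it.

\subsection{Lattice counting}

For $r>0$ define
\[
\beta_n(r)=\frac1{v_n}\int_{Y_n}\#\{\gamma\in\Gamma_n\setminus\{e\}:d(x,\gamma x)\le r\}\,dx .
\]
Note that $\beta_n(r)=0$ if $r<2\InjRad_{Y_n}$.

\begin{lemma}\label{lem:count}
Under {\normalfont\textbf{(UND)}}, the number $\#\{\gamma\in\Gamma_n:d(x,\gamma y)\le r\}$ is bounded in terms of $r$, uniformly in $n$ and in $x,y\in X$. If {\normalfont\textbf{(BSC)}} also holds, then $\beta_n(r)\to0$ for every $r$.
\end{lemma}

\begin{proof}
The open balls $B(\gamma y,r_0)$ with $d(x,\gamma y)\le r$ are disjoint and lie in $B(x,r+r_0)$. Comparing volumes gives the first claim. So the integrand in $\beta_n(r)$ is bounded. It vanishes where the injectivity radius exceeds $r/2$, which gives the second claim.
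\end{proof}

\subsection{Decay of correlations}

We use the Kunze--Stein phenomenon in the form proved by Cowling \cite{Cow}.

\begin{theorem}\label{thm:KS}
For every $q>2$ there is $c_q$ such that $\norm{f_1*f_2}_{L^q(G)}\le c_q\norm{f_1}_{L^2(G)}\norm{f_2}_{L^2(G)}$.
\end{theorem}

Equivalently, convolution by $f$ has norm at most $c_q\norm f_{L^{q'}}$ on $L^2(G)$, where $q'$ is the conjugate exponent. The same bound then holds for $\pi(f)$ in any tempered unitary representation $\pi$. By duality,
\begin{equation}\label{eq:tempered}
\norm{\langle\pi(\cdot)\xi,\eta\rangle}_{L^q(G)}\le c_q\norm\xi\norm\eta
\end{equation}
for all vectors $\xi,\eta$. The next lemma is standard. We recall its proof because we need it for vectors that are not $K$-finite.

\begin{lemma}\label{lem:mix}
Under {\normalfont\textbf{(GAP)}} there are $p\in(1,\infty)$ and $C$ such that, for all $n$ and all $f_1,f_2\in L^2_0(Z_n)$,
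\[
\norm{\langle\varrho(\cdot)f_1,f_2\rangle}_{L^p(G)}\le C\norm{f_1}_{L^2}\norm{f_2}_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $\pi=\bigoplus_nL^2_0(Z_n)$. Since no simple factor has almost invariant vectors, there is $\theta>0$ such that the matrix coefficients of smooth vectors of $\pi$ are $O(e^{-\theta|g|})$; see \cite[Section 2.4]{KM}. Balls in $G$ grow at most exponentially, so these coefficients lie in $L^{2l}(G)$ for some integer $l\ge1$. Hence $\pi^{\otimes l}$ has a dense set of vectors with square-integrable coefficients, and so it is tempered \cite[Theorem 1]{CHH}. Apply \eqref{eq:tempered} with $q=3$ to $f_1^{\otimes l}$ and $f_2^{\otimes l}$. This gives the claim with $p=3l$.
\end{proof}

\section{Spectral theory of bundle Laplacians}\label{sec:spec}

\subsection{Cut-offs of finite range}

Fix $\kappa$ as in \textbf{(PER)}; if $W_n=0$ we may take $\kappa=1+\norm B$. The spectra of $H$ and $H_n$ lie in $[1-\kappa,\infty)$, and that of $\wH_n$ lies in $(-\kappa,\infty)$.

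Let $\cP$ be the algebra of functions
\[
h(\lambda)=\varphi\big(\sqrt{\lambda+\kappa}\big),\qquad \lambda\ge-\kappa,
\]
where $\varphi$ is real and even and $\widehat\varphi\in C_c^\infty(\R)$. We say that $h$ has \emph{range} $r$ if $\supp\widehat\varphi\subset[-r,r]$. In that case
\[
h(H)=\frac1{2\pi}\int_{-r}^r\widehat\varphi(t)\cos\big(t\sqrt{H+\kappa}\big)\,dt .
\]
By elliptic regularity and finite speed of propagation \cite{CGT}, the kernel of $h(H)$ is smooth and supported where $d(x,y)\le r$. Since $H$ is $G$-invariant,
\begin{equation}\label{eq:conv}
(h(H)\psi)(z)=\int_Gk_h(g)\psi(zg)\,dg,
\end{equation}
where $k_h\in C_c^\infty(G;\End V)$ is supported in $\{|g|\le r\}$ and satisfies
\[
k_h(k_1gk_2)=\sigma(k_1)k_h(g)\sigma(k_2),\qquad k_h(g^{-1})=k_h(g)^* .
\]
Solutions of the wave equation on $Y_n$ lift to $X$. Hence the right-hand side of \eqref{eq:conv}, applied to $\psi\in L^2(Z_n;V)$, equals $h(H_n)\Pi\psi$. The kernel of this operator on $Z_n$ is $\sum_{\gamma\in\Gamma_n}k_h(z^{-1}\gamma z')$. Finally, $\mu(h)=\tr k_h(e)$.

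\begin{lemma}\label{lem:Lq}
For $h\in\cP$ and $q>2$ we have $\norm{k_{h^2}}_{L^q(G)}\le c_q\,\mu(h^2)$.
\end{lemma}

\begin{proof}
We have $k_{h^2}=k_h*k_h$. Evaluating at the identity gives
\[
\mu(h^2)=\int_G\tr\big(k_h(g)k_h(g)^*\big)\,dg=\norm{k_h}_{L^2(G)}^2 .
\]
Also $|k_{h^2}|\le|k_h|*|k_h|$ pointwise. Now apply Theorem~\ref{thm:KS}.
\end{proof}

Fix a strictly positive function $w\in\cP$. To obtain one, take for $\varphi$ the convolution of a Gaussian with $\varphi_0^2$, where $\varphi_0\neq0$ is real and even and $\widehat{\varphi_0}\in C_c^\infty(\R)$.

\begin{lemma}\label{lem:approx}
For every real $f\in C_c(\R)$ and $\eps>0$ there is $h\in\cP$ with $|f-h|\le\eps w$ on $[-\kappa,\infty)$.
\end{lemma}

\begin{proof}
The even functions $\varphi$ with $\widehat\varphi\in C_c^\infty$ are dense in the even Schwartz functions. So $\cP$ is uniformly dense in the real continuous functions on $[-\kappa,\infty)$ that vanish at infinity. Choose $h_0\in\cP$ with $|f/w-h_0|\le\eps$, and put $h=h_0w$.
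\end{proof}

\subsection{Large scale spectral bounds}

\begin{lemma}\label{lem:weyl}
Assume {\normalfont\textbf{(BSC)}} and {\normalfont\textbf{(UND)}}. Then $v_n^{-1}\Tr f(H_n)\to\mu(f)$ for all $f\in\cP$ and all $f\in C_c(\R)$. If {\normalfont\textbf{(PER)}} also holds, then:
\begin{enumerate}
\item[\emph{(i)}] for every $L$ there is $C_L$ such that $\cN_n((-\infty,L])\le C_Lv_n$ for all $n$;
\item[\emph{(ii)}] $\norm{W_nh(H_n)}_{\HS}^2=o(v_n)$ for every $h\in\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h\in\cP$ have range $r$. Since $|z^{-1}\gamma z|=d(zo,\gamma zo)$,
\[
\frac1{v_n}\Tr h(H_n)=\frac1{v_n}\int_{Z_n}\sum_{\gamma\in\Gamma_n}\tr k_h(z^{-1}\gamma z)\,dz=\mu(h)+O_h(\beta_n(r)).
\]
By Lemma~\ref{lem:count} this tends to $\mu(h)$. In particular $\Tr w(H_n)=O(v_n)$, and Lemma~\ref{lem:approx} extends the convergence to $C_c(\R)$.

It follows that $H_n$ has $O(v_n)$ eigenvalues below any fixed level. By the min-max principle and \textbf{(PER)}, $\cN_n((-\infty,L])$ is at most the number of eigenvalues of $H_n$ that do not exceed $C_0(L+\kappa)-\kappa$. This proves (i).

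For (ii), let $0\le i\le 2$. The kernel of $\nabla^ih(H)$ is bounded and supported where $d(x,y)\le r$. The kernel $T_{n,i}(x,y)$ of $\nabla^ih(H_n)$ is its sum over $\Gamma_n$. By Lemma~\ref{lem:count}, $T_{n,i}$ is bounded uniformly in $n$, and it vanishes if $d(x,y)>r$. Hence $\sup_x\int_{Y_n}|T_{n,i}(x,y)|^2dy\le C_h$. It follows that $\norm{b_{n,i}\nabla^ih(H_n)}_{\HS}^2\le C_h\norm{b_{n,i}}_{L^2}^2=o(v_n)$.
\end{proof}

\subsection{The density of states}\label{sec:plancherel}

The spectral projection of $H$ onto $\{\lambda\}$ is $G$-invariant and has a smooth kernel. It therefore vanishes if and only if $\mu(\{\lambda\})=0$, so $\Lambda$ is the set of atoms of $\mu$. This is all that the positive part of Theorem~\ref{thm:main} needs. For part (b) and for Theorem~\ref{thm:eff} we use more precise information.

Let $\Omega$ be the Casimir operator of $G$ associated with the metric. Then $H=-\Omega+B'$ for a self-adjoint $B'\in\End_K(V)$. Decompose $V$ into eigenspaces of $B'$ and apply Harish-Chandra's Plancherel theorem \cite{HC}; see \cite[Section 2]{Olb} for the computation in the case of forms. The result is a finite sum
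\begin{equation}\label{eq:planch}
\mu(f)=\sum_i\int_{\R^{d_i}}f\big(t_i+|\xi|^2\big)\,p_i(\xi)\,d\xi ,
\end{equation}
where $t_i\in\R$, $d_i\ge0$, and the $p_i\geq0$ are continuous and of polynomial growth. The terms with $d_i=0$ are point masses. Each corresponds to a discrete series representation $\pi$ and an eigenspace $V'$ of $B'$, with eigenvalue $b'$, such that
\begin{equation}\label{eq:ds}
(\pi\otimes V')^K\ne0,\qquad t_i=b'-\pi(\Omega).
\end{equation}
We put $\mathcal T=\{t_i\}$. By \eqref{eq:planch}, $\mu$ has polynomial growth, and it has a locally bounded density on $\R\setminus\mathcal T$.

We shall also use the limit multiplicity formula \cite[Corollary 1.3]{ABB}. It states that if $G$ has trivial centre and \textbf{(BSC)} and \textbf{(UND)} hold, then the multiplicity of a discrete series representation $\pi$ in $L^2(Z_n)$ satisfies
\begin{equation}\label{eq:limmult}
m(\pi,\Gamma_n)/v_n\longrightarrow d(\pi)>0,
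\end{equation}
where $d(\pi)$ is the formal degree.

\section{Quantitative bounds on Hilbert--Schmidt norms}\label{sec:HS}

\subsection{Estimate for the unperturbed operator}

\begin{lemma}\label{lem:key}
Assume {\normalfont\textbf{(GAP)}}. There is a constant $C_1$, depending only on $X$, $G$, $\dim V$ and the constants in Lemma~\ref{lem:mix}, with the following property. If $h_1,h_2\in\cP$ have range $r$, then for every $n$ and every observable,
\[
\frac1{v_n}\norm{h_2(H_n)A_n^0h_1(H_n)}_{\HS}^2\le C_1\,\mu(h_1^2)\,\mu(h_2^2)+4\norm{k_{h_1^2}}_{L^\infty}\norm{k_{h_2^2}}_{L^1}\beta_n(4r+2r_m).
\]
\end{lemma}

\begin{proof}
Put $F_i=h_i(H_n)\Pi$. For $u\in\supp m$, let $a_u$ be the function $a_n(\cdot,u)$ minus its mean over $Z_n$. By \eqref{eq:obs}, the operator $h_2(H_n)A_n^0h_1(H_n)$, extended by zero to $L^2(Z_n;V)$, equals
\[
\int_GF_2\,a_u\,\varrho(u)F_1\,dm(u).
\]
Since $m$ is a probability measure, it suffices to prove the bound for $F_2\,a\,\varrho(u)F_1$. Here $u\in\supp m$ is fixed and $a=a_u$. Note that $a$ has mean zero and $\norm{a(z)}\le2$.

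The operators $F_2^2$ and $\varrho(u)F_1^2\varrho(u)^{-1}$ have the form \eqref{eq:conv}, with kernels
\[
\Phi_2(g)=k_{h_2^2}(g),\qquad\Phi_1(g)=k_{h_1^2}(u^{-1}gu).
\]
These are supported in $\{|g|\le2r\}$ and $\{|g|\le2r+2r_m\}$, respectively. We write the trace as an integral of kernels and unfold one of the two sums over $\Gamma_n$:
\begin{align*}
\norm{F_2\,a\,\varrho(u)F_1}_{\HS}^2
&=\Tr\big(F_2^2\,a\,\varrho(u)F_1^2\varrho(u)^{-1}a^*\big)\\
&=\int_{Z_n}\int_G\sum_{\gamma\in\Gamma_n}\tr\Big(\Phi_2(g)\,a(zg)\,\Phi_1(g^{-1}z^{-1}\gamma z)\,a(z)^*\Big)\,dg\,dz .
\end{align*}

A term of the sum vanishes unless $d(zo,\gamma zo)\le4r+2r_m$. So the total contribution of the terms with $\gamma\ne e$ is at most
\[
4\norm{\Phi_1}_{L^\infty}\norm{\Phi_2}_{L^1}\,\beta_n(4r+2r_m)\,v_n .
\]

In an orthonormal basis of $V$, the term $\gamma=e$ equals
\[
\sum_{i,j,k,l}\int_G\Phi_2(g)_{ij}\,\Phi_1(g^{-1})_{kl}\,\big\langle\varrho(g)a_{jk},a_{il}\big\rangle_{L^2(Z_n)}\,dg .
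\]
Each entry $a_{jk}$ lies in $L^2_0(Z_n)$ and has norm at most $2\sqrt{v_n}$. Let $p$ be as in Lemma~\ref{lem:mix} and put $q=2p/(p-1)$. Then $q>2$ and $2/q+1/p=1$. By H\"older's inequality and Lemma~\ref{lem:mix}, this term is at most
\[
4C(\dim V)^4\,\norm{\Phi_1}_{L^q}\norm{\Phi_2}_{L^q}\,v_n .
\]
Here we used that $G$ is unimodular, so that inversion preserves $L^q$-norms. For the same reason, $\norm{\Phi_1}_{L^q}=\norm{k_{h_1^2}}_{L^q}$. Lemma~\ref{lem:Lq} now gives the claim, with $C_1=4Cc_q^2(\dim V)^4$.
\end{proof}

\subsection{Bounds on the perturbation}

\begin{lemma}\label{lem:duhamel}
Assume {\normalfont\textbf{(BSC)}, \textbf{(UND)}} and {\normalfont\textbf{(PER)}}. For every real $f\in C_c(\R)$,
\[
\big\lVert f(\wH_n)-f(H_n)\big\rVert_{\HS}^2=o(v_n).
\]
Consequently the measures $v_n^{-1}\sum_j\delta_{\lambda_j}$ converge vaguely to $\mu$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:weyl}, both operators have $O(v_n)$ eigenvalues in any bounded set. By uniform approximation we may therefore assume that $f\in C_c^\infty(\R)$. Let $L>0$ lie to the right of $\supp f$. Choose $\chi\in C_c(\R)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\kappa,L]$. Then $f(H_n)=f(H_n)\chi(H_n)$, and so
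\begin{equation}\label{eq:split}
f(\wH_n)-f(H_n)=\big(f(\wH_n)-f(H_n)\big)\chi(H_n)+f(\wH_n)\big(1-\chi(H_n)\big).
\end{equation}

The range of $\chi(H_n)$ is a finite-dimensional, $H_n$-invariant space of smooth sections. Hence the Duhamel formula applies on it:
\[
\big(e^{it\wH_n}-e^{itH_n}\big)\chi(H_n)=i\int_0^te^{i(t-s)\wH_n}\,W_n\chi(H_n)\,e^{isH_n}\,ds .
\]
By Fourier inversion, the first term in \eqref{eq:split} has Hilbert--Schmidt norm at most
\[
\frac1{2\pi}\int_\R|t\widehat f(t)|\,dt\cdot\norm{W_n\chi(H_n)}_{\HS}\le C_f\sup_{[-\kappa,\infty)}(\chi/w)\,\norm{W_nw(H_n)}_{\HS}.
\]
For fixed $L$ this is $o(\sqrt{v_n})$, by Lemma~\ref{lem:weyl}(ii).

For the second term we use the form inequality in \textbf{(PER)}. It gives
\[
\norm{(1-\chi(H_n))\psi_j}^2\le\frac{\langle(H_n+\kappa)\psi_j,\psi_j\rangle}{L+\kappa}\le C_0\,\frac{\lambda_j+\kappa}{L+\kappa}.
\]
Taking adjoints and using Lemma~\ref{lem:weyl}(i), we obtain
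\[
\big\lVert f(\wH_n)(1-\chi(H_n))\big\rVert_{\HS}^2\le\frac{C_0}{L+\kappa}\sum_jf(\lambda_j)^2(\lambda_j+\kappa)\le\frac{C_f'\,v_n}{L+\kappa},
\]
where $C_f'$ does not depend on $L$ or $n$. Letting first $n\to\infty$ and then $L\to\infty$ proves the first claim.

Together with Lemma~\ref{lem:weyl}, it gives $v_n^{-1}\sum_jf(\lambda_j)^2\to\mu(f^2)$. Every non-negative function in $C_c(\R)$ is such a square, so the second claim follows.
\end{proof}

\subsection{A lower bound}

The next lemma shows that an observable made of random signs cannot be much smaller, on a space of eigensections, than Lemma~\ref{lem:key} allows.

\begin{lemma}\label{lem:lower}
Assume {\normalfont\textbf{(BSC)}, \textbf{(UND)}} and {\normalfont\textbf{(PER)}}. For every $L$ there are $c,C>0$ with the following property. Let $P$ be the orthogonal projection onto the span of $N$ of the eigensections $\psi_j$, all with $\lambda_j\le L$. Then there is a measurable function $a\colon Y_n\to\{\pm1\}$ such that
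\[
\norm{P(a-\langle a\rangle)P}_{\HS}^2\ge c\,\frac{N^2}{v_n}-C .
\]
\end{lemma}

\begin{proof}
Let $0<r<\min(1,r_0)$, to be fixed below. Take a maximal $r$-separated subset of $Y_n$, and let $\{Q\}$ be the associated Voronoi partition, with centres $x_Q$. Up to null sets,
\[
B(x_Q,r/2)\subset Q\subset B_Q:=B(x_Q,r).
\]
The number $N_r$ of cells is at most $C_rv_n$. The overlap of the balls $B_Q$ is bounded independently of $n$ and $r$.

Trivialise $E_n$ over $B_Q$ by radial parallel transport. In this trivialisation the connection form is bounded uniformly in $n$, $r$ and $Q$. Let $\pi_Q$ be the orthogonal projection onto the sections that are constant on $Q$ and vanish elsewhere. It has rank $\dim V$, and $\pi_Q\le\mathbf 1_Q$. The Poincar\'e inequality on $B_Q$ gives
\[
\norm{\mathbf 1_Q\psi-\pi_Q\psi}^2\le Cr^2\int_{B_Q}\big(|\nabla\psi|^2+|\psi|^2\big).
\]
Since $\kappa\ge1+\norm B$, each $\psi_j$ with $\lambda_j\le L$ satisfies
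\[
\norm{\nabla\psi_j}^2+\norm{\psi_j}^2\le\langle(H_n+\kappa)\psi_j,\psi_j\rangle\le C_0(L+\kappa).
\]
Summing over $Q$, we can fix $r$, depending on $L$ but not on $n$, so that $\sum_Q\norm{\pi_Q\psi_j}^2\ge\frac12$ for all such $j$. Hence
\[
\sum_Q\Tr(P\pi_QP)\ge N/2 .
\]
Now $0\le P\pi_QP\le P\mathbf 1_QP$, and $P\pi_QP$ has rank at most $\dim V$. Two applications of the Cauchy--Schwarz inequality give
\[
\sum_Q\norm{P\mathbf 1_QP}_{\HS}^2\ge\sum_Q\norm{P\pi_QP}_{\HS}^2\ge\frac1{\dim V}\sum_Q\big(\Tr P\pi_QP\big)^2\ge\frac{N^2}{4N_r\dim V}.
\]

Let $a=\sum_Q\epsilon_Q\mathbf 1_Q$, with independent uniform signs $\epsilon_Q$. Then
\[
\mathbb E\norm{PaP}_{\HS}^2=\sum_Q\norm{P\mathbf 1_QP}_{\HS}^2,\qquad
\mathbb E\langle a\rangle^2=\frac1{v_n^2}\sum_Q\Vol(Q)^2\le\frac C{v_n}.
\]
Moreover,
\[
\norm{P(a-\langle a\rangle)P}_{\HS}^2\ge\tfrac12\norm{PaP}_{\HS}^2-N\langle a\rangle^2 ,
\]
and $N\le C_Lv_n$ by Lemma~\ref{lem:weyl}(i). So the claimed bound holds in expectation, and hence for some choice of signs.
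\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
Let $f_1,f_2\in C_c(\R)$ be real. Then
\[
\nu_n(f_1^2\otimes f_2^2)=\frac1{v_n}\big\lVert f_2(\wH_n)A_n^0f_1(\wH_n)\big\rVert_{\HS}^2 .
\]
Given $0<\eps<1$, choose $h_i\in\cP$ with $|f_i-h_i|\le\eps w$, by Lemma~\ref{lem:approx}. Lemmas~\ref{lem:weyl} and~\ref{lem:duhamel} give
\[
\limsup_{n\to\infty}\frac1{\sqrt{v_n}}\big\lVert f_i(\wH_n)-h_i(H_n)\big\rVert_{\HS}\le\eps\,\mu(w^2)^{1/2}.
\]
The operator norms of $A_n^0$, $f_i(\wH_n)$ and $h_i(H_n)$ are bounded independently of $n$ and $\eps$. So we may replace $f_i(\wH_n)$ by $h_i(H_n)$, one factor at a time. By Lemmas~\ref{lem:key} and~\ref{lem:count},
\[
\limsup_{n\to\infty}\nu_n(f_1^2\otimes f_2^2)^{1/2}\le\big(C_1\,\mu(h_1^2)\,\mu(h_2^2)\big)^{1/2}+O(\eps).
\]
As $\eps\to0$ we have $\mu(h_i^2)\to\mu(f_i^2)$. Therefore
\begin{equation}\label{eq:product}
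\limsup_{n\to\infty}\nu_n(f_1^2\otimes f_2^2)\le C_1\,\mu(f_1^2)\,\mu(f_2^2).
\end{equation}

Now let $S\subset\R^2$ be compact and let $\eta>0$. Take a locally finite continuous partition of unity $\{\theta_i\}$ on $\R$, with supports of diameter at most $\eta$. Let $\Theta$ be the sum of the finitely many products $\theta_i\otimes\theta_l$ whose support meets $S$. Then $\mathbf 1_S\le\Theta\le\mathbf 1_{S_\eta}$, where $S_\eta$ is the closed $2\eta$-neighbourhood of $S$. Applying \eqref{eq:product} to each term, with $f_1=\sqrt{\theta_i}$ and $f_2=\sqrt{\theta_l}$, gives
\[
\limsup_{n\to\infty}\nu_n(S)\le C_1(\mu\otimes\mu)(\Theta)\le C_1(\mu\otimes\mu)(S_\eta).
\]
Letting $\eta\to0$ proves \eqref{eq:upper}.

For \eqref{eq:lower}, apply Lemma~\ref{lem:lower} to the spectral projection of $\wH_n$ onto $J$. This gives functions $a_n$ with
\[
\nu_n(J\times J)\ge c\,\big(\cN_n(J)/v_n\big)^2-C/v_n .
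\]
Since $J$ is open, Lemma~\ref{lem:duhamel} gives $\liminf_n\cN_n(J)/v_n\ge\mu(J)$. As $v_n\to\infty$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The interior of $I$ meets the support of $\mu$. So by Lemmas~\ref{lem:weyl} and~\ref{lem:duhamel} there are $c_I,C_I>0$ such that, for all large $n$,
\begin{equation}\label{eq:count}
c_Iv_n\le\cN_n(I)\le C_Iv_n .
\end{equation}

Suppose first that $I\cap\Lambda=\varnothing$. Let $\omega(\delta)$ be the supremum of $\mu(J)$ over the intervals $J\subset I$ of length at most $2\delta$. Since $I$ is compact and $\mu$ has no atoms in $I$, we have $\omega(\delta)\to0$ as $\delta\to0$. The compact set
\[
S(\tau,\delta)=\{(s,t)\in I\times I:|s-t-\tau|\le\delta\}
\]
satisfies $(\mu\otimes\mu)(S(\tau,\delta))\le\mu(I)\,\omega(\delta)$, by Fubini's theorem. Theorem~\ref{thm:pair} and \eqref{eq:count} give, for every $\tau$,
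\[
\limsup_{n\to\infty}\frac1{\cN_n(I)}\sum_{\substack{\lambda_j,\lambda_k\in I\\|\lambda_j-\lambda_k-\tau|\le\delta}}|M_{jk}|^2\le\frac{C_1\,\mu(I)}{c_I}\,\omega(\delta).
\]
This proves (2) and (3). For $\tau=0$ the sum contains all the terms with $j=k$, so (1) follows on letting $\delta\to0$.

We next prove (a). Let $\lambda\in\Lambda$ lie in the interior of $I$, and put $\alpha=\mu(\{\lambda\})>0$. By Lemma~\ref{lem:duhamel}, for every $\delta>0$,
\[
\liminf_{n\to\infty}\cN_n\big((\lambda-\delta,\lambda+\delta)\big)/v_n\ge\alpha .
\]
Hence we can choose $\delta_n\to0$ so slowly that $J_n=(\lambda-\delta_n,\lambda+\delta_n)$ satisfies $\cN_n(J_n)\ge\alpha v_n/2$ for all large $n$. Applying Lemma~\ref{lem:lower} to the spectral projection onto $J_n$, we obtain functions $a_n\colon Y_n\to\{\pm1\}$ with
\[
\sum_{\lambda_j,\lambda_k\in J_n}|M_{jk}|^2\ge\frac{c\alpha^2}4\,v_n-C .
\]
The left-hand side does not depend on the eigenbasis. Fix $\delta>0$. For large $n$ we have $J_n\subset I$ and $2\delta_n\le\delta$, so every term on the left occurs in the sum in (1) or in the sum in (2). By \eqref{eq:count}, the two normalised sums add up to at least $c\alpha^2/(4C_I)-o(1)$. This bound does not depend on $\delta$, so (1) and (2) cannot both hold.

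Finally we prove (b). Let $\lambda\in\Lambda\cap I$, and let $\pi$ and $V'$ be as in \eqref{eq:ds}, with $t_i=\lambda$. We have $L^2(E_n)=(L^2(Z_n)\otimes V)^K$. Each copy of $\pi$ in $L^2(Z_n)$ contributes the non-zero space $(\pi\otimes V')^K$, on which $H_n$ acts by $\lambda$. By \eqref{eq:limmult}, for large $n$,
\[
\dim\ker(H_n-\lambda)\ge m(\pi,\Gamma_n)\ge\tfrac12d(\pi)\,v_n .
\]
Let $P$ be the projection onto this eigenspace, and let $a_n$ be given by Lemma~\ref{lem:lower}. Choose an orthonormal basis of the eigenspace that diagonalises the self-adjoint operator $Pa_nP$, and complete it to an eigenbasis of $H_n$. Then
\[
\sum_{\lambda_j=\lambda}|M_{jj}|^2=\norm{P(a_n-\langle a_n\rangle)P}_{\HS}^2\ge\frac{c\,d(\pi)^2}4\,v_n-C .
\]
By \eqref{eq:count}, property (1) fails.
\end{proof}

\section{Proof of the effective result}\label{sec:eff}

\begin{proof}[Proof of Theorem~\ref{thm:eff}]
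Put $R_*=1+2r_m$ and write $R=R_n\ge R_*$. We may assume that $I\subset[1-\kappa,\infty)$, since this half-line contains the spectrum of $H_n$. We use the variable $s=\sqrt{\lambda+\kappa}\ge1$.

Fix an even function $\varphi\ge0$ with $\varphi\ge1$ on $[-1,1]$ and $\widehat\varphi\in C_c^\infty((-\frac18,\frac18))$. Let $J\subset I$ be an interval of length at most $1/R$, and let $s_J$ be the value of $s$ at a point of $J$. Define
\[
h_J(\lambda)=\varphi\big(R(s-s_J)\big)+\varphi\big(R(s+s_J)\big).
\]
Then $h_J\in\cP$ has range $R/8$, and $h_J\ge1$ on $J$.

We claim that $\mu(h_J^2)\le C/R$, with $C$ independent of $J$ and $R$. Let $I'$ be a compact neighbourhood of $I$ that is disjoint from $\mathcal T$. On $I'$ the measure $\mu$ has a bounded density, by \eqref{eq:planch}, so $I'$ contributes $O(1/R)$. On the rest of the spectrum we have $|s\pm s_J|\ge cs$, and hence $h_J=O_N((Rs)^{-N})$ for every $N$. Since $\mu$ has polynomial growth, this part also contributes $O(1/R)$.

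Now apply Lemma~\ref{lem:key} to two such functions $h_J$ and $h_{J'}$. The error term vanishes, because $R/2+2r_m<2R$. We obtain
\[
\nu_n(J\times J')\le\frac1{v_n}\norm{h_{J'}(H_n)A_n^0h_J(H_n)}_{\HS}^2\le\frac C{R^2}.
\]
Divide $I$ into consecutive intervals of length $1/R$, the last of which may be shorter. There are $O(R)$ of them. For each such $J$, at most four intervals $J'$ contain a point $t$ with $|t'-t-\tau|\le1/R$ for some $t'\in J$. Summing the last bound over these $O(R)$ pairs proves the theorem.
\end{proof}

\end{document}
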